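# The Zilber–Pink conjecture for curves through a CM point of $\mathcal A_g$ and for curves in Hilbert modular varieties of odd degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Zilber–Pink conjecture for every Hodge generic curve over $\overline{\mathbb Q}$ in $\mathcal A_g$, $g\ge3$, that contains a CM point. We also prove it for all Hodge generic curves over $\overline{\mathbb Q}$ in Hilbert modular varieties of odd degree. On an arbitrary Hodge generic curve in $\mathcal A_g$, $g\ge4$, we show that all but finitely many simple fibres are Hodge generic or have a real quadratic endomorphism algebra. The proofs use Runge's method on level covers in place of $G$-functions.

## 1. Introduction

Curves are irreducible and defined over $\overline{\mathbb Q}$. A point or curve in a Shimura variety is *Hodge generic* if it lies in no proper special subvariety. There are no special divisors in $\mathcal A_g$ for $g\ge3$, or in Hilbert modular varieties of dimension at least $3$. For these varieties, Pink's form of the Zilber–Pink conjecture for curves therefore reads:

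> **(ZP)** A Hodge generic curve contains only finitely many points that are not Hodge generic.

### Previous results

Daw and Orr [DO3] proved the Zilber–Pink conjecture for curves in $\mathcal A_2$ with totally multiplicative degeneration. For $g\ge3$, under the same hypothesis, Daw–Orr [DO2, DO3] and Bhatta [Bh] treated the special subvarieties of simple PEL type.

Papas [P1] replaced the degeneration by an interior point with quaternionic multiplication. His height bound depends on the number of supersingular places of proximity; see also [DOP]. In 2026 OpenAI [O] removed this dependence and proved the conjecture for all Hodge generic curves in $\mathcal A_2$. Papas [P2] then proved it in $Y(1)^3$.

Daw and Papas [DP] obtained cases in $\mathcal A_3$ conditional on a Lang–Trotter conjecture. The cases of CM points and of a fixed generalised Hecke orbit are known in all dimensions [Ts, RY]. I know of no Hodge generic curve over $\overline{\mathbb Q}$ in $\mathcal A_g$, $g\ge3$, for which (ZP) was previously proved.

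### New results

Write $\mathrm{Hg}(A)$ for the Hodge group of $A$ and $\mathrm{End}^0(A)$ for its geometric endomorphism algebra.

**Theorem A.** *Let $g\ge3$ and let $C\subset\mathcal A_g$ be a Hodge generic curve. Suppose that $C$ contains a CM point or, more generally, a point $o$ with $\dim\mathrm{Hg}(A_o)\le g$. Then (ZP) holds for $C$.*

This covers all special subvarieties, whether or not they are of PEL type.

**Example.** For each $g\ge3$, the Jacobian of $y^2=x^{2g+1}+x+t$ has Hodge group $\mathrm{Sp}_{2g}$ for all but finitely many $t\in\mathbb C$. Indeed, $x^{2g+1}+x$ has $2g$ distinct critical values, so the monodromy is Zariski dense [AC]. The curve with $t=0$ is a quotient of the Fermat curve of degree $4g$, so its Jacobian has CM.

The next two theorems need no distinguished point.

**Theorem B.** *Let $g\ge3$ and let $C\subset\mathcal A_g$ be any Hodge generic curve. Only finitely many $s\in C$ satisfy one of the following:*

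1. *$\dim\mathrm{Hg}(A_s)\le g(g+1)/2$;*
2. *$\mathrm{End}^0(A_s)$ is a totally real field of degree at least $3$, and $g\ge4$;*
3. *$\mathrm{End}^0(A_s)$ is an imaginary quadratic field.*

*Consequently, if $g\ge4$, then for all but finitely many $s$ with $A_s$ isogenous to a power of a simple abelian variety, either $s$ is Hodge generic or $\mathrm{End}^0(A_s)$ is a real quadratic field. If $g\ge5$ is odd, all but finitely many simple fibres are Hodge generic.*

Case 1 includes quaternionic multiplication in every even dimension $g\ge 4$.

**Theorem C.** *Let $F$ be a totally real field of degree at least $3$ with no subfield of index $2$, for instance of odd degree. Then (ZP) holds for every Hodge generic curve in a Hilbert modular variety attached to $F$.*

I do not prove (ZP) for all curves in $\mathcal A_g$. What remains are the non-simple fibres with large Hodge group, real quadratic multiplication, and real cubic multiplication when $g=3$.

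### Method and credit

At each place where a point $s$ is close to a fixed centre $o$, the torsion of $A_s$ is identified with that of $A_o$. Runge's method shows that, if $s$ has large height, these identifications cannot be confined to a set of small density modulo $N$. Frobenius elements then confine them to such a set.

I take the use of an interior centre from [P1, DOP], where it is traced to André and Beukers. Two important ideas come from [O]: comparing a point with its Frobenius conjugate, and isolating finitely many isogeny correspondences (Lemma 4.1). No result of [O] or [P2] is assumed. Runge's method is used in the tradition of [Bo, BP], and Lemma 6.1 is a variant of a criterion in [BGS].

The new ingredients are the étale form of the argument, which applies to arbitrary Hodge groups, and the obstructions of §§6–7. We also prove a Masser–Wüstholz type estimate for the whole Mumford–Tate group (Theorem 8.1).

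## 2. Set-up

The letter $c$ denotes positive constants that depend only on the fixed data and may change from line to line.

**The family.** Let $F$ be totally real of degree $e$. Put $g=ek$, $M=\mathrm{Res}_{F/\mathbb Q}\mathrm{Sp}_{2k}$ and $\mathfrak m=\mathrm{Lie}\,M$. The *Siegel case* is $F=\mathbb Q$, $g\ge3$. The *Hilbert case* is $k=1$, $e\ge3$. Fix $\overline{\mathbb Q}\subset\mathbb C$.

We may remove finitely many points of $C$, pass to a finite cover, and apply an isogeny. This gives a smooth curve $S$ over a Galois number field $K\neq\mathbb Q$ and a principally polarised abelian scheme $A\to S$. It has a full level $3$ structure and an action of $F$ up to isogeny, and its generic Hodge group is $M$.

Let $\Lambda$ be the integral first homology of one fibre, and put $V=\Lambda\otimes\mathbb Q$. Choosing paths, we identify each $H_1(A_s,\mathbb Z)$ with $\Lambda$. Then $H_s:=\mathrm{Hg}(A_s)$ is a subgroup of $M$, with Lie algebra $\mathfrak h_s$.

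By André's normality theorem [An], the monodromy group $\Gamma$ is Zariski dense in $M$. By strong approximation [No], it surjects onto $M(\mathbb Z/N)$ for all $N$ prime to some integer $N_0$. The same holds for the finitely many Galois conjugates of the family. We mark their data by primes.

We use three standard facts. The first two follow from Deligne's theorem that Hodge classes on abelian varieties are absolute [De].

* **(H1)** For $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, the map $\sigma:T_\ell A_s\to T_\ell(\sigma A_s)$ carries one Hodge group to the other.
* **(H2)** $\mathrm{Gal}(\overline{\mathbb Q}/K(s))$ acts on $T_\ell A_s$ through the Mumford–Tate group $\mathbb G_mH_s$. Indeed, its action on integral Hodge classes of weight zero is finite and trivial modulo $3$, hence trivial.
* **(H3)** Mumford–Tate groups of $g$-dimensional abelian varieties form finitely many $\mathrm{GL}_{2g}(\mathbb C)$-conjugacy classes. Indeed, a maximal torus is generated by coroots and by cocharacters with weights $0,1$. This leaves finitely many root data and weight systems.

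**Centres.** Fix a point of $S$, and a rational function $x_0$ whose only zero on the completed curve is that point, say of order $j$. On the cover obtained by adjoining $x=x_0^{1/j}$, all zeros of $x$ are simple and lie above the chosen point. This device is due to Daw and Orr.

Replace $S$ by this cover, and call the zeros of $x$ the *centres*. After shrinking $S$ and enlarging $K$ and $N_0$, we may assume that:

* the centres are $K$-rational;
* $x:S\to U$ is finite étale, where $U\subset\mathbb A^1$ is open and contains $0$;
* all these data and properties extend over $\mathcal O_K[1/N_0]$.

Let $o$ be a centre, and view $\gamma\in M(\mathbb Z_\ell)$ as a map $T_\ell A_o\to T_\ell A_s$. The two Galois actions have the same multiplier, so (H2) gives
$$\sigma\gamma\sigma^{-1}\in H_s\gamma H_o\qquad\text{for }\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/K(s)).\tag{2.1}$$
Double cosets are taken over $\overline{\mathbb Q}_\ell$.

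**Places.** A *place* is an absolute value on $\overline{\mathbb Q}$ extending a standard one on $\mathbb Q$. Give the places above a place $w$ of a number field $L$ total mass $[L_w:\mathbb Q_w]/[L:\mathbb Q]$. A place is *good* if it is finite and prime to $N_0$.

For $s\in S(\overline{\mathbb Q})$ not a centre, and a set of places $\Omega$, put
$$d=[K(s):\mathbb Q]\ge2,\qquad h=h(x(s)),\qquad \lambda(\Omega)=\int_\Omega\log^+|1/x(s)|_v\,dv .$$
The set of all places has $\lambda=h$. The *size* of a polynomial is the maximum of its degree and the absolute logarithmic affine height of its coefficients.

**Lemma 2.1.** *Suppose that $Z\subset M(\overline{\mathbb Q}_\ell)$ lies in the zero set of a polynomial of bounded degree that does not vanish on $M$. Then the image of $Z\cap M(\mathbb Z_\ell)$ in $M(\mathbb F_\ell)$ has density at most $c/\ell$. The same holds for $M\times M'$.*

*Proof.* Choose monomials forming a basis of the functions of the given bounded degree on $M$. For large $\ell$ they remain independent on the geometrically irreducible variety $M_{\mathbb F_\ell}$. Write the polynomial in this basis and scale it to be primitive. Its reduction defines a hypersurface of bounded degree, which has $O(\ell^{\dim M-1})$ rational points. ∎

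The sets to which we apply this lemma are defined by fixed formulas involving Hodge groups and a bounded number of matrices. By (H3) they belong to finitely many constructible families, so their closures have bounded degree. **It therefore suffices to check that they are not Zariski dense.**

## 3. Runge's method on level covers

Let $N>1$ be prime to $N_0$. Let $S_N\to S$ be the scheme of ordered bases of $A[N]$. Each geometric component has degree $n=|M(\mathbb Z/N)|$ over $S$.

**Lemma 3.1.** *There is a regular function $y$ on $S_N$, injective on the fibre $x=0$, whose characteristic polynomial $\Phi(x,Y)$ over $K(x)$ lies in $\mathcal O_K[x,Y]$ and has size at most $N^c$.*

*Proof.* Embed the fibre power $A^{2g}\supset S_N$ in a fixed projective space, using a symmetric relatively ample bundle. The Silverman–Tate comparison of naive and canonical heights [Si] gives
$$h(P)\le c\,(1+h(x(P)))\qquad(P\in S_N(\overline{\mathbb Q})),$$
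uniformly in $N$. On a curve, ratios of heights tend to ratios of degrees. Hence $S_N$ has degree at most $N^c$.

Choose a quotient $y_0$ of linear forms, with integer coefficients bounded by $N^c$, that is finite and injective on the fibre $x=0$. The coefficients of its characteristic polynomial are rational functions of $x$, regular at $0$ and of degree at most $N^c$. At all but $N^c$ integers $t$, their values have height at most $N^c\log(2+|t|)$.

By rational interpolation and Cramer's rule, their numerators and denominators have size at most $N^c$. Now multiply $y_0$ by a common denominator in $\mathcal O_K[x]$ of size at most $N^c$ that does not vanish at $0$. ∎

For each point $a$ of the fibre $x=0$, let $y_a\in\overline{\mathbb Q}[[x]]$ be the expansion of $y$ at $a$. Then $\Phi=\prod_a(Y-y_a)$. Let $\Delta(x)$ be the discriminant of $\Phi$, so that $\Delta(0)\ne0$.

There is a function $\rho(v)\ge0$, depending only on $v|_K$, with $\int\rho\le N^c$, such that:

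* $|y|_v\le \exp(\rho(v))\max(1,|x|_v)^{\deg\Phi}$ on $S_N(\overline{\mathbb Q})$;
* the coefficient of $x^i$ in each $y_a$ has absolute value at most $\exp((i+1)\rho(v))$;
* $\Delta$ has no zero with $|x|_v<\exp(-\rho(v))$.

At finite places take $\rho(v)=-2\log|\Delta(0)|_v$ and apply Hensel's lemma. At infinite places the zeros of $\Delta$ have absolute value at least $\exp(-N^c)$, and Cauchy's estimate applies.

Call $v$ *near* if $|x(s)|_v<\exp(-\rho(v))$. For such $v$ and $\tilde s\in S_N$ above $s$, there is a unique $a=\mathrm{sp}_v(\tilde s)$ with $y(\tilde s)=y_a(x(s))$ in the completion at $v$.

Every function on $S_N$ integral over $\overline{\mathbb Q}[x]$ has the form $R(x,y)/\Delta(x)$ with $R$ a polynomial. Apply this to the translates of $y$ and to the idempotents of the components. It follows that $\mathrm{sp}_v$ commutes with $\mathrm{GL}_{2g}(\mathbb Z/N)$ and preserves geometric components. It therefore determines a centre $o_v$ and an isomorphism
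$$\gamma_v:A_{o_v}[N]\to A_s[N],\qquad\gamma_v\in M(\mathbb Z/N),$$
which sends the basis $\mathrm{sp}_v(\tilde s)$ to $\tilde s$. These have two properties.

* **(S1)** For $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/K(s))$ we have $o_{\sigma v}=o_v$ and $\gamma_{\sigma v}=\sigma\gamma_v\sigma^{-1}$.
* **(S2)** If $v$ is good and prime to $N$, then $s\equiv o_v$ modulo $v$, and $\gamma_v$ is the identification through the common reduction.

The first is transport of structure. For the second, the integral model of $S_N$ is finite étale, so it splits over $\mathcal O[[x]]$, where $\mathcal O$ is the ring of integers of a large enough local field. The $y_a$ are the values of $y$ on its sections.

For a good place $v\nmid\ell$ with $|x(s)|_v<1$, we also write $\gamma_v\in M(\mathbb Z_\ell)$ for the identification of Tate modules through the common reduction.

**Proposition 3.2.** *Let $0<\eta\le1$. Let $\Omega$ be a set of places at which $|x(s)|_v<1$, with $\lambda(\Omega)\ge\eta h$.*

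*(a) If $(o_v,\gamma_v)$ takes fewer than $\eta n/6$ values on the near places of $\Omega$, then $h\le(N/\eta)^c$.*

*Now let $s'$ be a point of a conjugate curve $S'$, with $h(x'(s'))=h$ and $|x'(s')|_v=|x(s)|_v$ on $\Omega$. Let $q$ be the number of values of $(o_v,\gamma_v,o'_v,\gamma'_v)$ on the places of $\Omega$ that are near for both points.*

*(b) If $q<\eta^2n^2/36$, then either $h\le(N/\eta)^c$, or $Q(x(s),x'(s'))=0$ for a nonzero polynomial $Q$ of size at most $(N/\eta)^c$.*

*(c) Let $Q\neq0$ have size at most $B$. Suppose that $(s,s')$ lies on a component $W$ of $\{Q(x,x')=0\}\subset S\times S'$ that dominates both factors. Suppose also that the monodromy of $W$ modulo $N$ is $M(\mathbb Z/N)\times M'(\mathbb Z/N)$. If $q<\eta n^2/(6B)$, then $h\le(BN/\eta)^c$.*

*Proof.* In (a) put $W=S$, and in (b) put $W=S\times S'$. In both cases start with $Q=0$ and $B=1$. Say that a quantity is *controlled* if it is at most $(BN/\eta)^c$.

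Lift the given point to a point $\tilde z$ of the level cover. Let $\widetilde W$ be the component of the preimage of $W$ containing $\tilde z$. Put $D=n\deg\Phi$ and $J=\lceil5D/\eta\rceil\le6D/\eta$. In the three cases use the monomials
$$x^iy^j,\qquad x^ix'^{i'}y^jy'^{j'},\qquad x^iy^jy'^{j'}\qquad(0\le i,i'<D,\ \ 0\le j,j'<n).$$
They are linearly independent on $\widetilde W$, because the $y^j$, respectively the $y^jy'^{j'}$, form a basis of its function field over that of $W$. Their numbers are $Dn$, $D^2n^2$ and $Dn^2$.

We seek a nonzero linear combination $P$ of them with the following property. For each value $(a,a')$ of the specialisation of $\tilde z$ on $\Omega$,
$$P(x,x',y_a(x),y'_{a'}(x'))\equiv Q\,R_{a,a'}\pmod{(x,x')^J}\tag{3.1}$$
for some polynomial $R_{a,a'}$ of degree less than $J$. In (a) the primed variables are omitted.

Each value imposes at most $J$, $J^2$ or $BJ$ linear conditions on $P$, respectively. By hypothesis a solution with $P\ne0$ exists. The linear system for the coefficients of $P$ and the $R_{a,a'}$ has controlled dimensions and height. By Cramer's rule its solution space has a basis of controlled height. We choose a basis vector with $P\ne0$.

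The bounds involving $\rho$ now give a function $\rho_1\ge\rho+\rho'$, with controlled integral, such that
$$\log|P(\tilde z)|_v\le\rho_1(v)+2D\big(\log^+|x(s)|_v+\log^+|x'(s')|_v\big)\quad\text{for all }v,$$
$$\log|P(\tilde z)|_v\le(J+1)\rho_1(v)+J\log|x(s)|_v\quad\text{for }v\in\Omega .$$
When $|x(s)|_v<\exp(-\rho_1(v))$, the second bound follows by evaluating the difference of the two sides of (3.1), which is a series of order at least $J$. Otherwise it follows from the first bound.

If $P(\tilde z)\ne0$, the product formula gives
$$J\eta h\le4Dh+(J+1)\int\rho_1 .$$
Since $J\eta\ge5D$, the height $h$ is controlled.

Suppose that $P(\tilde z)=0$. Let $T$ be a new variable. Take successive resultants of $T-P$ with $\Phi$, with $\Phi'$ in (b) and (c), and with $Q$ in (c), eliminating $y$, $y'$ and $x'$ respectively. Then divide by the largest possible power of $T$. This gives a polynomial $\chi$ of controlled size with $\chi|_{T=0}\ne0$.

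Since $P$ is nonzero on the irreducible variety $\widetilde W$, we still have $\chi|_{T=P}=0$ there. So $\chi|_{T=0}$ vanishes at $\tilde z$. In (b) this is the required polynomial. In (a) and (c) it is a polynomial in $x$ alone, so $h$ is controlled. ∎

## 4. Curves in $S\times S'$

Let $W\subset S\times S'$ be a closed irreducible curve dominating both factors. Call it *exceptional* if the pullbacks of $A$ and $A'$ become isogenous over a finite cover of $W$.

**Lemma 4.1.** *There are only finitely many exceptional curves.*

*Proof* (after [O]). Let $\mathcal D=\mathfrak H_k^e$. Let $X\subset\mathcal D$ be the closed irreducible analytic curve above the moduli image of $S$ that contains the image of the period map. Its stabiliser $G_X\subset\mathrm{Aut}(\mathcal D)$ is closed and contains the image of $\Gamma$. By Zariski density, $\mathrm{Lie}\,G_X$ is an ideal of $\mathfrak m_{\mathbb R}$.

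If this ideal were nonzero, $X$ would contain a factor $\mathfrak H_k\times\{\mathrm{pt}\}$. Then $k=1$, $X$ would equal that factor, and $\Gamma$ would fix a point of the other factors. This contradicts Zariski density.

So $G_X$ is discrete, and it acts properly discontinuously on $X$, preserving area. By the Schwarz lemma, $\Gamma\backslash X$ has finite area. Hence the image of $\Gamma$ has finite index in $G_X$.

The isogeny over an exceptional curve induces an isomorphism $\delta:\mathcal D\to\mathcal D'$ with $\delta X=X'$. The graph of $\delta|_X$ determines the moduli image of $W$, and hence determines $W$ up to finitely many choices. This image depends only on the coset $\delta\Gamma$. All such $\delta$ lie in one coset of $G_X$, which proves the lemma. ∎

**Lemma 4.2.** *Suppose that $W$ is not exceptional and lies in $\{Q(x,x')=0\}$, where $Q\neq0$, $\deg Q\le B$ and $B\ge2$. There is an integer $1\le R\le\exp(B^c)$ such that, for every prime $\ell\nmid R$ splitting completely in $F$, the monodromy of $W$ modulo $\ell$ is $M(\mathbb F_\ell)\times M'(\mathbb F_\ell)$.*

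*Proof.* Let $\Gamma_W\subset\Gamma\times\Gamma'$ be the monodromy group of the smooth part of $W$. Its two projections have index at most $cB$.

*Step 1: $\Gamma_W$ is Zariski dense in $M\times M'$.* The Lie algebras $\mathfrak m,\mathfrak m'$ are $\mathbb Q$-simple. If density fails, Goursat's lemma shows that the Lie algebra of the closure is the graph of an isomorphism between them.

Over $\mathbb C$, both $V$ and $V'$ are the sum of the standard representations of the simple factors. So they are isomorphic local systems on a finite cover of $W$. The flat homomorphisms form a one-dimensional $F$-vector space. By the theorem of the fixed part, it carries an $F$-linear Hodge structure of weight $0$. Since $F$ is totally real, this structure has type $(0,0)$. This produces an isogeny, contrary to the hypothesis.

*Step 2: $\Gamma_W$ has generators with entries at most $\exp(B^c)$.* Away from at most $B^c$ points of $\mathbb C$, the map $x:W\to\mathbb C$ is a covering of degree at most $cB$. The complement of those points retracts onto a graph made of at most $B^c$ line segments. So the fundamental group of the covering is generated by loops made of at most $B^c$ lifted segments.

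Cut $U$ and $U'$ along fixed disjoint parallel rays from their punctures, and trivialise the local systems on the resulting sheets. Put the segments in general position. By Bézout's theorem, the $x$- and $x'$-images of a lifted segment cross the rays at most $cB^2$ times. Each crossing contributes one of finitely many fixed matrices. This proves the claim.

*Step 3.* By Step 1, $\mathrm{Hom}_{\Gamma_W}(\mathfrak m,\mathfrak m')=0$. By Step 2, the linear system expressing this has a nonzero maximal minor of absolute value at most $\exp(B^c)$. Let $R$ be that absolute value times the product of the primes up to $cB$.

Let $\ell\nmid R$ split completely in $F$. The group $M(\mathbb F_\ell)=\mathrm{Sp}_{2k}(\mathbb F_\ell)^e$ is generated by elements of order $\ell$, so it has no proper subgroup of index less than $\ell$. Thus $\Gamma_W$ surjects onto both $M(\mathbb F_\ell)$ and $M'(\mathbb F_\ell)$.

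If it does not surject onto their product, Goursat's lemma gives a common simple quotient $\mathrm{PSp}_{2k}(\mathbb F_\ell)$. Every automorphism of this group comes from $\mathrm{PGSp}_{2k}(\mathbb F_\ell)$. Hence the reductions of $\mathfrak m$ and $\mathfrak m'$ have isomorphic nonzero direct summands as $\Gamma_W$-modules. This contradicts $\ell\nmid R$. ∎

For each exceptional $W$, fix a smooth curve $W^*$, a finite surjection $W^*\to W$, and an isogeny $\phi:A\to A'$ over $W^*$. The generic endomorphism algebras equal $F$. So $\phi$ conjugates $F$ to $F$, and $m=\phi^\dagger\phi$ lies in $F$, where $\dagger$ denotes the polarisation adjoint.

Enlarge $N_0$ so that these data extend to integral models away from $N_0$. We also require that, away from $N_0$:

* the model of $W^*$ is finite over that of $S\times S'$;
* its fibres over pairs of centres are flat;
* $F$ is unramified and $m$ is a unit.

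## 5. Frobenius at the places of proximity

In the Hilbert case, call an automorphism of $\mathfrak m_{\overline{\mathbb Q}_\ell}$ *admissible* if it is semisimple and not the identity. In the Siegel case, call it admissible if it equals $\mathrm{Ad}\,u$, where $u\in\mathrm{Sp}_{2g}$ is semisimple and
$$\dim\ker(u-1)=\dim\ker(u+1).$$

**Proposition 5.1.** *There is a constant $c$ with the following property. Suppose that $\dim H_s+\dim H_o<\dim M$ for the centres $o$, and that $h>d^c$. Then there are a centre $o$, a set $\Omega$ of good places with $\lambda(\Omega)\ge h/c$ at which $s\equiv o$, and quasi-isogenies $\pi_v$ $(v\in\Omega)$ of the common reductions $\bar A_v$, such that:*

1. *$\pi_v$ normalises $\mathrm{End}^0(A_s)$ and $\mathrm{End}^0(A_o)$, and $\pi_v\pi_v^\dagger$ is a non-square in $F$.*
2. *For each prime $\ell$ there are automorphisms $\theta_s,\theta_o$ of $\mathfrak m_{\overline{\mathbb Q}_\ell}$, preserving $\mathfrak h_s,\mathfrak h_o$ respectively, such that all $\gamma_v$ with $v\in\Omega$, $v\nmid\ell$, lie in*
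$$Z=\{\gamma\in M:\ \gamma\theta\gamma^{-1}\in\theta_s\,\mathrm{Ad}H_s\ \text{ for some admissible }\theta\in\theta_o\,\mathrm{Ad}H_o\}.\tag{5.1}$$

*Proof.* Put $L=K(s)$. Whenever we apply Proposition 3.2 to good places, we first discard those dividing $N$. Among two coprime choices of $N$, at least one loses at most half of the proximity $\lambda$. We always make such a choice.

*Step 1: places that are not good.* These lie above at most $cd$ places of $L$. Take $N=\ell$ prime, and consider the near places above one place of $L$. By (S1) and (2.1), their $\gamma_v$ are reductions of integral points of a single double coset $H_s\gamma H_o$. This double coset is not dense.

By Lemma 2.1, the pair $(o_v,\gamma_v)$ takes at most $cdn/\ell$ values in total. Choose $\ell$ of size a large constant times $d$. Since $h>d^c$, Proposition 3.2(a) shows that these places have proximity less than $h/4$.

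*Step 2: Frobenius classes.* Fix a centre $o$ and an embedding $\tau:L\to\overline{\mathbb Q}$. Let $\Omega(o,\tau)$ be the set of good places $v$ at which $s\equiv o$, and for which some Frobenius element $\sigma_v\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ at $v$ restricts to $\tau$.

There are at most $cd$ such sets. They cover the good places with $|x(s)|_v<1$. Choose $\eta=1/(cd)$ so that the sets with $\lambda<\eta h$ together have proximity at most $h/4$.

Consider a set with $\lambda\ge\eta h$. Put $S'=\tau S$, $s'=\tau s$ and $o'=\tau o$. Since $\sigma_v$ preserves $v$, we have on this set
$$|x'(s')|_v=|x(s)|_v,\qquad s'\equiv o',\qquad\gamma'_v=\sigma_v\gamma_v\sigma_v^{-1}.$$
Fix an extension $\tilde\tau$ of $\tau$ to $\overline{\mathbb Q}$. Then $\tilde\tau^{-1}\sigma_v$ fixes $L$, so (2.1) gives
$$\tilde\tau^{-1}\gamma'_v\tilde\tau\in H_s\gamma_vH_o .$$
This condition on $(\gamma_v,\gamma'_v)$ defines a non-dense subset of $M\times M'$. So the pair takes at most $cn^2/\ell$ values modulo $\ell$.

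Apply Proposition 3.2(b) with $\ell$ of size a large constant times $d^2$. It places $(s,s')$ on a component $W$ of $\{Q=0\}$, where $Q$ has size at most $B=d^c$. If $W$ were a fibre of a projection, we would have $h\le d^c$. So $W$ dominates both factors.

Suppose that $W$ is not exceptional. The integer $R$ of Lemma 4.2 has at most $d^c$ prime factors. By Chebotarev's theorem there are two primes $\ell\nmid RN_0$ that split completely in $F$, exceed $cB/\eta$, and are polynomially bounded in $d$. Proposition 3.2(c) then gives $h\le d^c$, a contradiction. Hence $W$ is exceptional.

*Step 3: the exceptional classes.* By Lemma 4.1, only boundedly many points $s'$ have $(s,s')$ on an exceptional curve. The embedding $\tau$ is determined by $\tau|_K$ and $s'$. So boundedly many of the sets considered in Step 2 carry proximity at least $h/2$, and one of them has $\lambda\ge h/c$. Fix it, together with its curve $W$ and a point $w\in W^*$ above $(s,s')$.

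By our choice of $N_0$, at each place of this set $w$ is congruent to one of the boundedly many points $w_0\in W^*$ above $(o,o')$. Fix $w_0$ so that the corresponding subset $\Omega$ has $\lambda(\Omega)\ge h/c$.

Let $v\in\Omega$ have residue characteristic $p$. The isogenies $\phi_w$ and $\phi_{w_0}$ have the same reduction $\bar\phi:\bar A_v\to\bar A_v^{(p)}$. Put
$$\pi_v=\bar\phi^{-1}\circ\mathrm{Fr},$$
where $\mathrm{Fr}$ is the relative Frobenius. On the rational Tate module of $A_s$, it acts as $\phi_w^{-1}\sigma_v$. On that of $A_o$, it acts as $\phi_{w_0}^{-1}\sigma_v$. The map $\gamma_v$ intertwines these two actions.

It follows that $\pi_v$ normalises $F$ and both endomorphism algebras. Moreover $\pi_v\pi_v^\dagger=p/m$. This is a non-square in $F$, because $p$ is unramified and $m$ is a unit at $p$. This proves assertion 1, and also shows that $\pi_v$ normalises $M$.

Put $\theta_s=\mathrm{Ad}(\phi_w^{-1}\tilde\tau)$ and $\theta_o=\mathrm{Ad}(\phi_{w_0}^{-1}\tilde\tau)$. By (H1) and (H2), assertion 2 follows once we show that $\mathrm{Ad}\,\pi_v$ is admissible.

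Some power of $\pi_v$ commutes with $F$, and hence with its own adjoint. By positivity of the Rosati involution, $\pi_v$ is semisimple. If $\mathrm{Ad}\,\pi_v=1$, then $\pi_v\in F$, and $\pi_v\pi_v^\dagger=\pi_v^2$ would be a square.

In the Siegel case, take $u=\pi_v/\sqrt{p/m}$. The characteristic polynomial of $\pi_v$ is rational, so the conjugate numbers $\pm\sqrt{p/m}$ are roots of equal multiplicity. ∎

## 6. Group theory

We work over $\mathbb C\cong\overline{\mathbb Q}_\ell$. For a semisimple operator $\theta$ on a space $\mathfrak k$, put $r(\mathfrak k)=\dim(\theta-1)\mathfrak k$. This is additive in exact sequences. If $\theta$ permutes the summands of a direct sum and fixes none of them, then $r$ is at least half the dimension.

**Lemma 6.1.** *Suppose that the set $Z$ in (5.1) is dense. Then some admissible $\theta$ preserves $\mathfrak h_o$ and a conjugate $\mathfrak h$ of $\mathfrak h_s$, and satisfies*
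$$r(\mathfrak m)\le r(\mathfrak h)+r(\mathfrak h_o).$$

*Proof.* The pairs $(\gamma,\theta)$ occurring in (5.1) form a constructible set. By generic smoothness, a smooth piece of it submerses onto $M$ at some point $(\gamma,\theta)$. Put $\mathfrak h=\gamma^{-1}\mathfrak h_s\gamma$.

Every $X\in\mathfrak m$ then lifts to a tangent vector $\big(\gamma(1+\varepsilon X),(1+\varepsilon\,\mathrm{ad}Y)\theta\big)$ with $Y\in\mathfrak h_o$. Differentiating the condition in (5.1) gives $X-\theta X+Y\in\mathfrak h$. Thus $(\theta-1)\mathfrak m\subset\mathfrak h+\mathfrak h_o$. Apply $\theta-1$ once more and use semisimplicity. ∎

**Lemma 6.2 (Siegel case).** *Let $\mathfrak h$ be the Lie algebra of a proper reductive subgroup of $\mathrm{Sp}_{2g}$, $g\ge3$. In (b) and (c), let $\theta=\mathrm{Ad}\,u$ be admissible and preserve $\mathfrak h$.*

*(a) If $\mathfrak h$ acts irreducibly on $V$, then $\dim\mathfrak h\le g(g+1)/2$.*

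*(b) If $\dim\mathfrak h\le g(g+1)/2$, then $r(\mathfrak h)<r(\mathfrak m)/2$.*

*(c) In all cases, $r(\mathfrak m/\mathfrak h)>g$.*

*Proof.* (a) If $\mathfrak h$ is not simple, it lies in $\mathfrak{sp}_{2a}\oplus\mathfrak{so}_b$ with $ab=g$ and $b\ge3$. The dimension of this algebra is $2a^2+a+b(b-1)/2\le g(g+1)/2$.

If $\mathfrak h$ is simple, we may assume $\dim\mathfrak h>2g$. The standard list of representations of dimension less than $\dim\mathfrak h$ leaves
$$(\mathfrak h,2g)=(C_3,14),\ (A_5,20),\ (B_5,32),\ (D_6,32),\ (B_6,64),\ (E_7,56).$$
Each of these satisfies the bound.

(b) The centraliser of $u$ is $\mathrm{Sp}_{m_0}^2\times\prod_{i\ge1}\mathrm{GL}_{m_i}$, with $m_0$ even and $\sum_{i\ge0}m_i=g$. In particular, every eigenvalue of $u$ has multiplicity at most $g$.

If at least two of the $m_i$ are nonzero, the centraliser has dimension at most $g^2-g+1$. Then $r(\mathfrak m)\ge g^2+2g-1>2\dim\mathfrak h$.

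Otherwise $u$ has exactly two eigenvalues, and $r(\mathfrak m)$ is $g^2+g$ or, for even $g$ only, $g^2$. The map that is $1$ on $\ker(\theta-1)$ and $-1$ on $(\theta-1)\mathfrak m$ is then an involutive automorphism of $\mathfrak m$. It is a polynomial in $\theta$, so it preserves $\mathfrak h$. The standard bound for involutions of reductive Lie algebras gives
$$2r(\mathfrak h)\le\dim\mathfrak h+\mathrm{rank}\,\mathfrak h\le(g^2+3g)/2<r(\mathfrak m).$$

(c) Write $r=r(\mathfrak m/\mathfrak h)$. Suppose first that $u$ and $\mathfrak h$ preserve both summands of a decomposition $V=V_1\perp V_2$, of dimensions $0<2a\le2b$. Let $a_\mu,b_\mu$ be the multiplicities of an eigenvalue $\mu$ of $u$ on the two summands, so that $a_\mu+b_\mu\le g$. The space $\mathfrak m/\mathfrak h$ surjects onto $\mathrm{Hom}(V_1,V_2)$. Hence
$$r\ge\sum_\mu a_\mu(2b-b_\mu)\ge\sum_\mu a_\mu(b-a+a_\mu)\ge2a(b-a+1)=g+(2a-1)(b-a).$$
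If $r=g$, then $a=b$, and there are $g$ eigenvalues with $a_\mu=1$ and $b_\mu=g-1$. This forces $g(g-1)\le g$, which is false. So $r>g$.

Now suppose that there is no such decomposition. Let $\mathfrak c$ be the centraliser of $\mathfrak h$ in $\mathfrak m$. It is reductive and $\theta$-stable.

*Suppose $\mathfrak c\ne0$.* Then $\mathfrak c$ contains a nonzero semisimple eigenvector $\alpha$ of $\theta$. This is clear if $\mathfrak c$ is toral. Otherwise we use that a semisimple automorphism of $[\mathfrak c,\mathfrak c]$ fixes a nonzero semisimple element.

If $\theta\alpha\ne\alpha$, then $\theta$ moves every eigenspace of $\mathrm{ad}\,\alpha$ with nonzero eigenvalue. Proper Levi subalgebras have codimension at least $4g-2$, so $r\ge2g-1>g$.

If $\theta\alpha=\alpha$, the eigenspaces of $\alpha$ in $V$ are stable under $u$ and $\mathfrak h$. They must therefore be two dual Lagrangians $E,E^*$. Then $\mathfrak m/\mathfrak h$ surjects onto $\mathrm{Sym}^2E\oplus\mathrm{Sym}^2E^*$. The eigenvalues $\pm1$ of $u$ have a common multiplicity $j$ on $E$. Hence
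$$r\ge2(g-2j+j^2)\ge2g-2>g.$$

*Suppose $\mathfrak c=0$.* Then every element of the commutant of $\mathfrak h$ in $\mathrm{End}\,V$ is self-adjoint. So $V=V_1\perp\dots\perp V_t$, with pairwise non-isomorphic irreducible summands. By our assumption, $u$ permutes them transitively. The space $\mathfrak m/\mathfrak h$ surjects onto $\bigoplus_{i<j}V_i\otimes V_j$.

* If $t=1$, then (a) and (b) give $r>r(\mathfrak m)/2\ge g^2/2>g$.
* If $t=2$, then $g$ is even, so $g\ge4$. Let $(e_i)$ be an eigenbasis of $u^2$ on $V_1$. Then $u$ interchanges the lines spanned by $e_i\otimes ue_j$ and $e_j\otimes ue_i$. Hence $r\ge g(g-1)/2>g$.
* If $t\ge3$, then $u$ moves every summand $V_i\otimes V_j$. Hence $r\ge g^2(t-1)/t>g$. ∎

Apply (c) to a proper Hodge group, with $u$ the complex structure. Then $r(\mathfrak m/\mathfrak h)$ is twice the codimension of the corresponding special subvariety. This recovers the absence of special divisors in $\mathcal A_g$. It also gives
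$$\dim M-\dim H_s>g\qquad\text{whenever }H_s\ne M.\tag{6.1}$$

**Lemma 6.3.** *Let $g\ge4$ and $t\ge3$. Let $V=V_1\perp\dots\perp V_t$ with summands of equal dimension, and let $E$ be the span of the projectors $P_i$. For generic $\gamma\in\mathrm{Sp}(V)$, only scalars normalise both $E$ and $\gamma E\gamma^{-1}$.*

*Proof.* Put $Q_j=\gamma P_j\gamma^{-1}$. A common normalising element permutes the $P_i$ and the $Q_j$, and preserves the matrix $(\mathrm{tr}\,P_iQ_j)$. So it suffices to find one $\gamma$ satisfying two open conditions:

* this matrix is preserved by no nontrivial pair of row and column permutations;
* the $P_i$ and $Q_j$ generate $\mathrm{End}\,V$.

Take $\gamma=\exp(\varepsilon X)$, where $\varepsilon$ is small and $X\in\mathfrak{sp}(V)$ is generic, with blocks $X_{ij}=-X_{ji}^\dagger$. The diagonal entries of the matrix tend to $\dim V_1$ as $\varepsilon\to0$. For $i\ne j$,
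$$\mathrm{tr}\,P_iQ_j=-\varepsilon^2\,\mathrm{tr}(X_{ij}X_{ji})+O(\varepsilon^3).$$
The leading coefficients distinguish the unordered pairs $\{i,j\}$. Since $t\ge3$, the first condition holds.

Next, $P_iQ_jP_j/\varepsilon\to X_{ij}$ for $i\ne j$. These blocks are isomorphisms $V_j\to V_i$, so it suffices to show that their products generate $\mathrm{End}\,V_1$. The product $Y=X_{12}X_{23}X_{31}$ is a generic element of $\mathrm{End}\,V_1$.

If $\dim V_1\ge4$, then $Y-Y^\dagger$ has distinct eigenvalues. In its eigenbasis, $Y+Y^\dagger$ has nonzero entries except between opposite eigenvalues. These two elements therefore generate $\mathrm{End}\,V_1$.

If $\dim V_1=2$, then $t\ge4$. The independent generic matrices $Y$ and $X_{12}X_{24}X_{41}$ generate $\mathrm{End}\,V_1$. ∎

**Lemma 6.4 (Hilbert case).** *Partition the factors of $\mathfrak m=\mathfrak{sl}_2^e$ into blocks of size $t\ge3$. Let $\mathfrak h$ be the sum of the diagonals of the blocks. If a semisimple automorphism $\theta$ preserves $\mathfrak h$, then $r(\mathfrak h)\le\frac49r(\mathfrak m)$.*

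*Proof.* Consider a cycle of $b$ blocks under $\theta$. On its first block, which we write as $\mathfrak{sl}_2\otimes\mathbb C^t$, the map $\theta^b$ is the tensor product of an automorphism $\theta_1$ of $\mathfrak{sl}_2$ and a permutation. Put $f=\dim\ker(\theta_1-1)\ge1$.

The cycle contributes $3b-f$ to $r(\mathfrak h)$. Each fixed point of the permutation contributes $3b-f$ to $r(\mathfrak m)$. Each of its cycles of length $j\ge2$ contributes at least
$$3bj-3\ge\tfrac34j(3b-1)\ge\tfrac34j(3b-f).$$
Summing gives $r(\mathfrak m)\ge\frac34t\,r(\mathfrak h)$. ∎

## 7. The height bounds

**Theorem 7.1.** *The bound $h\le d^c$ holds for the non-generic points in Theorem A, for the points of types 1–3 in Theorem B, and for the non-generic non-CM points in Theorem C.*

*Proof.* Suppose that $h>d^c$ with $c$ large. In each case we choose the centres, check that $\dim H_s+\dim H_o<\dim M$, and apply Proposition 5.1.

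Except in the last case, we then show that $Z$ is not dense, whatever the prime $\ell$. This suffices. Indeed, by Lemma 2.1, $\gamma_v$ then takes at most $cn/\ell$ values modulo $\ell$ on $\Omega$. Proposition 3.2(a), with $\ell$ large but bounded, bounds $h$ by a constant.

**Theorem A.** Take the centres above the given point. The dimension condition follows from (6.1). Since $r(\mathfrak h_o)\le\dim H_o\le g$, Lemmas 6.1 and 6.2(c) show that $Z$ is not dense.

In the remaining cases we may assume that the class of points in question is nonempty. We take the centres above one of its members.

**Theorem C.** The projection of $\mathfrak h_{s,\mathbb C}$ to each factor $\mathfrak{sl}_2$ is a Cartan subalgebra or the whole factor. By Galois conjugation, the same alternative holds for all factors. The first alternative gives a CM point.

In the second, Goursat's lemma shows that $\mathfrak h_{s,\mathbb C}$ is the sum of the diagonals for a Galois-stable partition of $\mathrm{Hom}(F,\mathbb C)$. Such a partition comes from a subfield $F'\subsetneq F$, and its blocks have size $[F:F']\ge3$. Thus $\dim H_s+\dim H_o\le2e<3e$. Since $r(\mathfrak m)>0$ for admissible $\theta$, Lemmas 6.1 and 6.4 show that $Z$ is not dense.

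**Theorem B, type 1.** We have $g(g+1)<\dim M$. Lemmas 6.1 and 6.2(b) show that $Z$ is not dense.

**Theorem B, type 2.** Treat each degree $t\ge3$ separately. Both Hodge groups have dimension at most $2g^2/t+g<\frac12\dim M$. An element normalising a Hodge group also normalises its commutant, which is the endomorphism algebra. So Lemma 6.3 shows that $Z$ is not dense.

**Theorem B, type 3.** Both Hodge groups have dimension at most $g^2$, so Proposition 5.1 applies. Here $Z$ may be dense, and we use the rationality of $\pi_v$ instead.

Choose $\alpha\in\mathrm{End}(A_s)$ and $\beta\in\mathrm{End}(A_o)$ with $\alpha^2=-a$ and $\beta^2=-b$, for positive integers $a,b$. Both are skew for $\dagger$. By the endomorphism estimate recalled in §8, we may take $ab\le(dh)^c$. For $v\in\Omega$, define elements of $\mathrm{End}(\bar A_v)$ by
$$\xi=\alpha\beta+\beta\alpha,\qquad\kappa=\alpha\beta-\beta\alpha .$$
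The element $\xi$ is self-adjoint and commutes with $\alpha$ and $\beta$. The element $\kappa$ is skew, anticommutes with $\alpha$ and $\beta$, and satisfies $\kappa^2=\xi^2-4ab$.

The characteristic polynomial of $\xi$ is $f_v^2$, where $f_v\in\mathbb Z[X]$ is monic of degree $g$. For odd $\ell$ with $v\nmid\ell$, the reduction of $f_v$ modulo $\ell$ depends only on $\gamma_v$ modulo $\ell$.

For $\ell\nmid2ab$, consider three kinds of separable monic $f\in\mathbb F_\ell[X]$ of degree $g$, prime to $X^2-4ab$:

* **(I)** $f$ is irreducible and its roots have nonzero sum;
* **(II)** $f$ is a linear factor times an irreducible factor;
* **(III)** $f$ has roots $z_1,z_2\in\mathbb F_\ell$ such that $(z_1^2-4ab)(z_2^2-4ab)$ is a non-square.

*Claim 1: $f_v$ cannot have reductions of all three kinds.* Suppose that it does. By (I), $E=\mathbb Q(\xi)$ is a field of degree $g$, and $\mathrm{tr}\,\xi\ne0$. By (II), the Galois group of $f_v$ is doubly transitive. Since $g\ge3$, the field $E$ has no quadratic subfield.

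The elements $\alpha,\kappa$ generate a quaternion algebra over $E$. The rational Tate module has rank $2$ over $E\otimes\mathbb Q_\ell$. Hence the commutant of $\alpha$ and $\beta$ in $\mathrm{End}^0(\bar A_v)$ is $E$.

By Proposition 5.1, $\pi_v$ conjugates $\alpha$ to $\pm\alpha$ and $\beta$ to $\pm\beta$. The signs agree, because $\mathrm{tr}\,\xi\ne0$.

If both signs are positive, then $\pi_v\in E$. So $\pi_v^2=\pi_v\pi_v^\dagger$ is a rational non-square, and $E$ has a quadratic subfield. This is a contradiction.

If both signs are negative, then $\pi_v=z\kappa$ with $z\in E$. So $z^2(\xi^2-4ab)=-\pi_v\pi_v^\dagger$ is a nonzero rational number. By Hensel's lemma, the roots in (III) give two embeddings $E\to\mathbb Q_\ell$. The two images of $\xi^2-4ab$ are units in the same square class, which contradicts (III).

*Claim 2: for large $\ell\nmid ab$, each kind occurs for a proportion at least $\epsilon=\epsilon(g)>0$ of the elements $\gamma\in M(\mathbb F_\ell)$.* Each kind contains $\gg\ell^g$ polynomials $f$. Fix one of them, and put $\bar E=\mathbb F_\ell[X]/(f)$. The relations
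$$\alpha^2=-a,\qquad\beta^2=-b,\qquad\alpha\beta+\beta\alpha=X$$
define a quaternion algebra over $\bar E$, which is split. It acts on $\bar E^2$, and $\alpha,\beta$ are skew for the symplectic form $\mathrm{Tr}_{\bar E/\mathbb F_\ell}\circ\det$.

Over $\mathbb F_\ell$, a symplectic space of dimension $2g$ with a skew operator of given nonzero scalar square is unique up to isomorphism. Indeed, it is a Hermitian space or a pair of dual spaces. So $f$ arises from some $\gamma$.

It then arises from the whole double coset of $\gamma$ under the centralisers of $\alpha$ and $\beta$. These are unitary or general linear groups, each of order $\gg\ell^{g^2}$. The stabiliser of $\gamma$ is $\{z\in\bar E:z^2=1\}$, of order at most $2^g$. So $f$ arises from $\gg\ell^{2g^2}$ elements. As $|M(\mathbb F_\ell)|\le\ell^{2g^2+g}$, the claim follows.

Now let $N$ be a product of $j$ large primes not dividing $abN_0$. By the two claims, $\gamma_v$ takes at most $3(1-\epsilon)^jn$ values modulo $N$ on the places of $\Omega$ prime to $N$.

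Take $j$ to be a large constant. We can find two coprime choices of $N$ with $N\le(\log dh)^c$. Applying Proposition 3.2(a) to one of them gives $h\le(\log dh)^c$. This contradicts $h>d^c$ for large $c$. ∎

## 8. From heights to finiteness

Let $A$ be a principally polarised abelian variety of dimension $g$ over a number field $L\subset\mathbb C$. Put
$$B=\max\big(2,[L:\mathbb Q],h_{\rm Fal}(A)\big).$$
Choose a symplectic basis of $\Lambda=H_1(A,\mathbb Z)$ whose period matrix $\tau$ lies in Siegel's fundamental domain. We use three known estimates, in which $c$ depends only on $g$.

* **Isogeny estimate** [GR, Théorème 1.4]. Every abelian variety $L$-isogenous to $A$ receives an $L$-isogeny from $A$ of degree at most $B^c$.
* **Endomorphism estimate** [MW]; see also [DO1, Theorem 6.5]. The discriminant of $\mathrm{End}(A_{\mathbb C})$ for the Rosati form is at most $B^c$.
* **Matrix lemma** [Au]. The entries of $\mathrm{Im}\,\tau$ are at most $B^c$.

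**Theorem 8.1.** *In this basis, the Lie algebra $\mathfrak g$ of the Mumford–Tate group of $A$ is spanned by integer matrices with entries at most $B^{c}$, where $c$ depends only on $g$.*

A related use of Faltings' theorems to control integral structures appears in [RY].

*Proof.* After an extension of bounded degree, $A[3]$ is rational over $L$. Then Galois acts through the Mumford–Tate group, and all endomorphisms are defined over $L$.

By the matrix lemma, the Hodge norm on $\mathrm{End}(\Lambda)_{\mathbb R}$ is within a factor $B^c$ of the coordinate norm. On endomorphisms of $A$ it is the Rosati norm. By Minkowski's second theorem, $\mathrm{End}^0(A)$ is therefore spanned by integer matrices with entries at most $B^c$.

Let $\mathcal C\subset\mathrm{End}(\Lambda)$ be the commutant of $\mathrm{End}(A)$. By Cramer's rule, $\mathcal C_{\mathbb Q}$ is also spanned by such matrices. The trace form is nondegenerate on this semisimple algebra. So the dual lattice of $\mathcal C$ satisfies
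$$b_1\mathcal C^\vee\subset\mathcal C\qquad\text{for some integer }1\le b_1\le B^c.\tag{8.1}$$

Put $\mathcal E=\mathrm{End}(\Lambda)\otimes\widehat{\mathbb Z}$. Let $\mathcal R\subset\mathcal E$ be the closed additive span of the Galois image. We claim that
$$b_2\,\mathcal C\subset\mathcal R\qquad\text{for some integer }1\le b_2\le B^c.\tag{8.2}$$

View $\mathcal E$ as the full Tate module of $A^{2g}$, with Galois acting by left multiplication. For each $j\ge1$, the open Galois-stable subgroup $\mathcal R_j=\mathcal R+j!\,\mathcal E$ is the Tate module of an abelian variety $L$-isogenous to $A^{2g}$. The isogeny estimate gives an endomorphism $f$ of $A^{2g}$ and an integer $b_2\le B^c$ with
$$b_2\mathcal R_j\subset f(\mathcal E)\subset\mathcal R_j .$$
The middle term contains $b_2\cdot1$ and is stable under left multiplication by $\mathcal C$. Hence $b_2\mathcal C\subset\mathcal R_j$. One value of $b_2$ occurs for infinitely many $j$, which proves (8.2).

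Fix a prime $\ell$. A compact subgroup of a connected reductive $\ell$-adic group lies in a hyperspecial subgroup after a finite extension of the field. This is a consequence of the Bruhat–Tits fixed point theorem; see [La, Lemma 2.4]. So, over the ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_\ell$, the Mumford–Tate group has a split reductive model $\mathcal G$ such that $\mathcal G(\mathcal O)$ contains the Galois image.

Some lattice in the standard representation is stable under $\mathcal G$. It is stable under both Galois and $\mathrm{Lie}\,\mathcal G$. Thus $\mathrm{tr}(XY)\in\mathcal O$ for every $X\in\mathrm{Lie}\,\mathcal G$ and every $Y$ in the $\ell$-part of $\mathcal R$.

Put $\mathfrak g_{\mathbb Z}=\mathfrak g\cap\mathrm{End}(\Lambda)$. Since $\mathfrak g\subset\mathcal C_{\mathbb Q}$, the inclusions (8.1) and (8.2) give
$$b_1b_2\,\mathrm{Lie}\,\mathcal G\subset\mathfrak g_{\mathbb Z}\otimes\mathcal O .$$
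In a Chevalley basis, the trace form on $\mathrm{Lie}\,\mathcal G$ has a nonzero integer discriminant $\delta$. It depends only on the root datum and the weights, so it is independent of $\ell$ and bounded by (H3). Letting $\ell$ vary, we find that $\mathrm{disc}(\mathfrak g_{\mathbb Z})$ divides $(b_1b_2)^{2\dim\mathfrak g}\delta$.

The Hodge adjoint is an involution preserving $\mathfrak g_{\mathbb R}$. So the covolume of $\mathfrak g_{\mathbb Z}$ for the Hodge norm equals $|\mathrm{disc}(\mathfrak g_{\mathbb Z})|^{1/2}\le B^c$. Minkowski's second theorem and the comparison of norms finish the proof. ∎

We return to the family over $S$. The last step follows the Pila–Zannier strategy, with a dimension count like the one used in [O] for $g=2$.

**Proposition 8.2.** *For each $c_0$, only finitely many $s\in S(\overline{\mathbb Q})$ satisfy $H_s\ne M$ and $h\le d^{c_0}$.*

*Proof.* Let $\nu=ek(k+1)/2$ be the dimension of the Shimura variety. For a tuple $\xi$ of $4g^2$ complex $2g\times2g$ matrices, write $\langle\xi\rangle$ for its span. Let $\mathcal I$ be the constructible set of pairs $(\xi,E)$, with $E\subset\mathbb C^{2g}$ a subspace of dimension $g$, such that:

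* $E=\ker(I+i)$ for some $I\in\langle\xi\rangle$ with $I^2=-1$;
* the natural map $\langle\xi\rangle\to\mathrm{Hom}(E,\mathbb C^{2g}/E)$ has rank at most $\nu-2$.

The differential of $I\mapsto\ker(I+i)$ is a restriction of a constant multiple of this natural map. So every fibre $\mathcal I_\xi$ has dimension at most $\nu-2$.

Let $\widetilde C$ be the preimage of the moduli image of $S$ in Siegel's fundamental domain. It is definable in $\mathbb R_{\rm an,exp}$ by [PS]. We view it inside the Grassmannian, using the Hodge filtration.

The Zariski closure of any local analytic branch of the preimage in Siegel space is stable under a conjugate of $\Gamma$. It is therefore stable under a conjugate of $M(\mathbb C)$, and has dimension $\nu$. Hence every algebraic set of smaller dimension meets $\widetilde C$ in a countable set.

Let $s$ be as in the statement. Its conjugates over $K$ have the same degree and height, and they are non-generic by (H1). Their fibres have Faltings height at most $c(1+h)\le d^c$. They give at least $d/c$ distinct points $E\in\widetilde C$.

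By Theorem 8.1, each of these points has an integral tuple $\xi$, with entries at most $d^c$, that spans its Mumford–Tate algebra. We have $(\xi,E)\in\mathcal I$. Indeed, $I$ is the complex structure, and the rank in question is the dimension of a proper special subvariety.

Apply the counting theorem of Habegger and Pila [HP, Corollary 7.2] to the definable set
$$\{(\xi,E)\in\mathcal I:\ \xi\text{ real},\ E\in\widetilde C\}.$$
The theorem says the following for each $\varepsilon>0$. If the points with $\xi$ rational of height at most $T$ have more than $c(\varepsilon)T^\varepsilon$ distinct second coordinates, then the set contains a continuous definable path $(\xi(t),E(t))$ with $\xi(t)$ semialgebraic and $E(t)$ nonconstant.

If $d$ is large, we obtain such a path. The path $\xi(t)$ lies in a complex algebraic set of dimension at most $1$. So $E(t)$ lies in an algebraic set of dimension at most $\nu-1$. That set meets $\widetilde C$ in uncountably many points, which is a contradiction.

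Thus $d$ is bounded. Then $h$ is bounded too, and Northcott's theorem gives finiteness. ∎

**Proof of Theorems A, B and C.** Combine Theorem 7.1 with Proposition 8.2. In Theorem C, the CM points are finite in number by the André–Oort theorem [Ts].

It remains to deduce the last two assertions of Theorem B. If $A_s$ is isogenous to a proper power, its Hodge group embeds in $\mathrm{Sp}_{2j}$ with $2j\le g$. So $s$ is of type 1.

Suppose that $A_s$ is simple and $s$ is not Hodge generic. If $\mathrm{End}^0(A_s)=\mathbb Q$, then $s$ is of type 1 by Lemma 6.2(a). If $\mathrm{End}^0(A_s)$ has Albert type II or III, its centraliser in $\mathrm{Sp}_{2g}$ has dimension at most $g(g+1)/2$. If it has Albert type IV and is not imaginary quadratic, the centraliser has dimension at most $g^2/2$. These points are of type 1 as well.

The remaining algebras are imaginary quadratic fields and totally real fields of degree at least $2$. For $g\ge4$, types 2 and 3 cover all of them except the real quadratic fields. A real quadratic field can occur only when $g$ is even. ∎
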